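# Almost Polynomial NP-Hardness of Path Coloring in Planar Graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** The input to the Path Coloring problem is an undirected $n$-vertex graph and a set of demand pairs. Every pair must receive a path and a color, so that paths of equal color are disjoint, and the number of colors is to be minimized. The problem is also known as routing in rounds, and as routing and wavelength assignment. It has an $\tilde O(\sqrt n)$-approximation algorithm, whereas the strongest previous hardness that we know of is $(\log n)^{1/3-\epsilon}$, assuming $\mathsf{NP}\not\subseteq\mathsf{ZPTIME}(n^{\mathrm{poly}\log n})$.

We prove that Path Coloring is NP-hard to approximate within $n^{\Omega(1/(\log\log n)^5)}$. If NP has no subexponential-time algorithms, the factor improves to $n^{\Omega(1/(\log\log\log n)^5)}$. Both bounds hold for edge-disjoint and for node-disjoint paths, even in planar graphs of maximum degree 3.

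The proof is a deterministic many-one reduction from 3-Coloring. We show that routing in a planar graph can simulate a two-prover game with many rounds. We then construct such a game in which honest provers produce every accepting transcript equally often.

## 1 Introduction

An instance of Path Coloring consists of an undirected $n$-vertex graph $G$ and a set $\mathcal M$ of pairs of vertices, called *demand pairs*. The vertices in these pairs are the *terminals*, and a terminal may belong to several pairs. A solution connects each pair by a path and colors the paths. In Edge-PC, paths of the same color must be edge-disjoint, and in Node-PC they must be node-disjoint. We write $\chi_E$ and $\chi_N$ for the minimum numbers of colors, so $\chi_E\le\chi_N$.

Edge-PC is a basic model of all-optical networks, where colors are wavelengths [RU94, AR95]. Reading colors as time steps gives the problem of routing all pairs in the fewest rounds [Kle96]. Both versions are covering counterparts of the Edge-Disjoint Paths (EDP) and Node-Disjoint Paths (NDP) problems, which ask for the largest number of pairs that fit in one round. EDP and NDP have $O(\sqrt n)$-approximation algorithms [KS04, CKS06], and applying these repeatedly gives an $\tilde O(\sqrt n)$-approximation for Path Coloring [AR95].

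The known lower bounds are far smaller. Andrews et al. [ACG+10] proved it hard to distinguish instances that fit in one round from instances in which every round serves at most a $(\log n)^{-1/3+\epsilon}$ fraction of the pairs, unless $\mathsf{NP}\subseteq\mathsf{ZPTIME}(n^{\mathrm{poly}\log n})$. To our knowledge, the resulting factor $(\log n)^{1/3-\epsilon}$ was the best hardness for Path Coloring in undirected graphs.

More is known for EDP and NDP. Chuzhoy, Kim and Nimavat [CKN17, CKN18] showed that they are hard to approximate within $2^{\Omega(\log^{1-\epsilon}n)}$ unless NP has randomized quasi-polynomial algorithms. They also obtained the factor $n^{\Omega(1/(\log\log n)^2)}$ unless NP has randomized subexponential algorithms. Such statements do not transfer directly to Path Coloring, since one large round says nothing about the pairs that it leaves out. We prove that Path Coloring is hard to approximate within an almost polynomial factor, assuming only $\mathsf P\ne\mathsf{NP}$.

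**Other Related Work.** Edge-PC has constant-factor approximations on trees and cycles [RU94], and a $\mathrm{poly}(\log\log n)$-approximation on two-dimensional meshes [Rab96]. If the paths are prescribed and only the colors are chosen, polynomial hardness is known [Li10]. That version can encode graph coloring through the intersections of the paths. In our setting the solution chooses its own paths, and can avoid intersections that a reduction tries to impose.

**Our Results and Techniques.** We prove the following two theorems, in which $c>0$ is an absolute constant.

**Theorem 1.1.** *Given an integer $W$ and an instance of Path Coloring on an $n$-vertex planar graph of maximum degree 3, it is NP-hard to distinguish between*
$$\chi_N\le W\qquad\text{and}\qquad \chi_E> W\cdot n^{c/(\log\log n)^5}.$$
*In particular, Edge-PC and Node-PC are NP-hard to approximate within $n^{c/(\log\log n)^5}$.*

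**Theorem 1.2.** *Suppose that $\mathsf{NP}\not\subseteq\mathsf{DTIME}(2^{n^\delta})$ for some $\delta>0$. Then neither problem has a polynomial-time $n^{c/(\log\log\log n)^5}$-approximation, even on planar graphs of maximum degree 3.*

Whether the factor can be made a fixed power of $n$ remains open.

The reduction passes through *nested games*, in which each of two provers answers a sequence of increasingly informative questions. Every accepting transcript becomes a demand pair. The terminals lie in nested boxes, one box for each partial conversation with a prover, and few edges leave each box. A separator theorem splits any routing into small clusters at every level of the nesting, and we decode a strategy from these clusters.

Three ingredients of this part come from [CKN18]:

- a cable of parallel paths that visits all groups of terminals;
- shared terminals, which force the routed pairs to form matchings;
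- the use of separators to extract clusters from a routing.

Nested boxes with narrow openings appear in [CKN17]. The reduction of [CKN18] handles a one-round game, and uses adaptive oracle calls to deal with clusters that concentrate on few questions. We rule out such clusters by a mixing property. The resulting errors accumulate additively, which lets us use about $\log\log n$ rounds. These extra rounds make it possible to obtain very small soundness from a game of polynomial size.

A coloring must serve every pair, so honest provers must be able to produce every accepting transcript, and equally often. This is a zero-knowledge requirement, of the kind that Feige and Kilian [FK98] used for the chromatic number. Our game combines the vanishing test of [BS08] with repeated degree reduction, as in [RS97, DFK+11, DHK15]. It hides the witness by adding polynomials that vanish on the relevant points, a standard device in algebraic zero knowledge (see [BCGV16]). We arrange these steps so that two provers suffice, exchanging roles in every round.

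**Organization.** Section 2 collects the tools we use, and Section 3 defines nested games and states the two reductions. Section 4 derives Theorems 1.1 and 1.2. The reductions are proved in Sections 5 and 6.

## 2 Preliminaries

Logarithms have base 2. Degree means total degree, and $\mathbb F$ is a field with $q$ elements. We write 3COL for the NP-complete problem of deciding whether a graph is 3-colorable.

**Separators.** A *string graph* is the intersection graph of a family of connected vertex sets in a planar graph.

**Theorem 2.1 ([Lee17]).** *There is a constant $c_0\ge1$ such that every string graph with $k$ vertices and $k'$ edges has a set of at most $c_0\sqrt{k'}$ vertices whose removal leaves components of at most $2k/3$ vertices each.*

We also need a standard fact, which is used in [CKN18] as well.

**Observation 2.2.** *In a graph of maximum degree 3, any $k$ edge-disjoint paths of positive length include at least $k/9$ node-disjoint paths.*

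*Proof.* A vertex shared by two of the paths is an endpoint of one of them, and each endpoint lies on at most two other paths. So at most $4k$ pairs of paths intersect, and Turán's theorem applies. ∎

**Low-Degree Testing.** We use the line-point test in its list-decoding form.

**Theorem 2.3 ([AS03]; see also [HKSS24]).** *There is a constant $c'$ for which the following holds. Let $0<\delta<1/2$, let $q\ge(m\Delta/\delta)^{c'}$, and let $f:\mathbb F^m\to\mathbb F$. Then there is a list $\mathcal G_0$ of at most $\delta^{-c'}$ polynomials of degree at most $\Delta$ such that, for every assignment of polynomials $g_\ell$ of degree at most $\Delta$ to the lines $\ell$ of $\mathbb F^m$,*
$$\Pr_{\ell,\ y\in\ell}\big[g_\ell(y)=f(y),\text{ and }P(y)\ne f(y)\text{ for all }P\in\mathcal G_0\big]\le\delta .$$

**Surfaces.** Let $\gamma:\mathbb F\to\mathbb F^m$ be a polynomial curve and $Z$ a nonconstant univariate polynomial, both of degree at most $K$. A pair $\mu=(u,v)\in(\mathbb F^m)^2$ defines the *surface*
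$$S(t,s)=\gamma(t)+Z(t)\,u+s\,v .$$
We choose $\mu$ uniformly, and we choose the parameter $\tau=(t,s)$ uniformly from $\mathcal T=\mathbb F\times(\mathbb F\setminus\{0\})$.

**Observation 2.4.** *For every fixed $\tau\in\mathcal T$, the point $S(\tau)$ is uniform in $\mathbb F^m$. If $\varphi:\mathbb F^m\to\mathbb R$ has mean zero, then*
$$\mathbf E_\mu\Big[\big(\mathbf E_\tau\,\varphi(S(\tau))\big)^2\Big]\le \frac Kq\,\mathbf E[\varphi^2].$$

*Proof.* The first assertion holds because $s\neq0$. The points $S(t,s)$ and $S(t',s')$ are independent unless $Z(t')=Z(t)s'/s$, which has probability at most $K/q$ over $t'$. Expand the square. Independent pairs contribute zero, and every other pair contributes at most $\mathbf E[\varphi^2]$. ∎

The next lemma is proved in the Appendix. Its list size is linear in $1/\theta$, which matters because we apply it many times in succession.

**Lemma 2.5.** *There is a constant $c_1\ge2$ for which the following holds. Let $0<\theta<1/2$, let $q\ge(mK\Delta/\theta)^{c_1}$, and let $f:\mathbb F^m\to\mathbb F$. Then there is a list $\mathcal G$ of at most $4/\theta$ polynomials of degree at most $\Delta$ with the following property. For all $\gamma$ and $Z$ as above, with probability at least $1-\theta$ over $\mu$, every bivariate polynomial of degree at most $\Delta$ that agrees with $f\circ S$ on at least a $\theta$ fraction of $\mathcal T$ equals $P\circ S$ for some $P\in\mathcal G$.*

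## 3 Nested Games

In a nested game, a verifier draws a random seed and talks to a left and a right prover for $L+1$ rounds. We identify a question with the set of seeds that produce it.

**Definition 1.** A *nested game of depth $L$* has a finite set $\Omega$ of *seeds*. For each *level* $0\le j\le L$ it has a label set $\Lambda_j$ and three partitions $\mathcal U_j,\mathcal V_j,\mathcal K_j$ of $\Omega$. Their parts are called *left questions*, *right questions* and *contexts*, respectively. We require that:

- **(N1)** $\mathcal U_j$ and $\mathcal V_j$ refine $\mathcal K_j$, and all parts of $\mathcal K_j$ have the same size;
- **(N2)** for $j\ge1$, $\mathcal U_j$ refines $\mathcal U_{j-1}$ and $\mathcal V_j$ refines $\mathcal V_{j-1}$;
- **(N3)** $\mathcal K_0=\{\Omega\}$, and $\mathcal K_j\in\{\mathcal U_{j-1},\mathcal V_{j-1}\}$ for $j\ge1$.

Let $\Lambda=\Lambda_0\times\dots\times\Lambda_L$ and $R=|\Lambda|$. Each seed $\omega$ has a set $\mathrm{Acc}(\omega)\subseteq\Lambda\times\Lambda$ of accepting transcripts. At least half of the seeds are designated *good*. Every good seed has exactly $\rho R$ accepting transcripts, for a common integer $\rho\geq 1$, and the other seeds have none. The *size* of the game is $N=|\Omega|R$.

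Questions on different sides or levels are regarded as distinct, even if they coincide as sets. A *strategy* $\sigma$ gives each level-$j$ question a label in $\Lambda_j$. The labels of the left and the right questions containing $\omega$ form a transcript $\sigma(\omega)\in\Lambda\times\Lambda$. The strategy *wins* on $\omega$ if $\sigma(\omega)\in\mathrm{Acc}(\omega)$. The *value* of the game is the largest fraction of seeds on which a strategy wins.

**Definition 2.** The game is *$\lambda$-mixing* if the following holds for every level $j$ and every context $\kappa\in\mathcal K_j$. Whenever $U\subseteq\kappa$ is a union of left level-$j$ questions and $V\subseteq\kappa$ is a union of right level-$j$ questions, a uniform seed in $\kappa$ satisfies
$$\Pr[U\cap V]\le\Pr[U]\Pr[V]+\lambda\sqrt{\Pr[U]\Pr[V]} .$$

**Intuition.** One color class will run $R$ honest strategies side by side. Together they should use every label of every question, so that a cheating solution finds no spare terminals. Different color classes should cover the accepting transcripts evenly. The next definition expresses both requirements.

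**Definition 3.** A *family* specifies a permutation $\pi_{Q,c_{<j}}$ of $\Lambda_j$ for every level $j$, level-$j$ question $Q$, and prefix $c_{<j}\in\Lambda_0\times\dots\times\Lambda_{j-1}$. For each $c\in\Lambda$, it defines the strategy $\sigma_c$ that answers $Q$ with $\pi_{Q,c_{<j}}(c_j)$.

The game is *uniformly satisfiable* if there is a distribution over families such that, for every good seed $\omega$, the transcript $\sigma_c(\omega)$ is uniform in $\mathrm{Acc}(\omega)$. Here $c\in\Lambda$ is uniform and independent of the family.

The two reductions are as follows.

**Theorem 3.1.** *Let $\Gamma$ be a graph with $\nu$ vertices, where $\nu$ is sufficiently large. Let $L=\lceil\log\log\nu\rceil+1$, and let $h\ge\nu^{1/L^3}$ be an integer. In deterministic time $h^{O(L^3)}$ one can construct a $(1/h)$-mixing nested game of depth $L$ and size $h^{L^3}\le N\le h^{O(L^3)}$, such that:*

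- *if $\Gamma$ is 3-colorable, the game is uniformly satisfiable;*
- *otherwise, its value is at most $3L\cdot h^{-1/L}$.*

**Theorem 3.2.** *Given a nested game of depth $L\ge1$ and size $N$, one can construct in deterministic time $\mathrm{poly}(N,L)$ an instance of Path Coloring on a planar graph of maximum degree 3 with $N\le n\le O(LN^4)$ vertices, such that:*

- *if the game is uniformly satisfiable, then $\chi_N\le\rho\lceil2\log N+1\rceil$;*
- *if, for some integer $\beta\geq 1$, the game is $(1/\beta)$-mixing and has value at most $\beta^{-6L-7}$, then $\chi_E\ge\Omega(\rho\beta/2^L)$.*

## 4 The Hardness Proof

Let $\Gamma$ be an instance of 3COL with $\nu$ vertices. We apply Theorem 3.1 and then Theorem 3.2, and we set
$$W=\rho\lceil2\log N+1\rceil,\qquad \beta=\lfloor h^{1/(20L^2)}\rfloor .$$
Since $\log h\ge(\log\nu)/L^3$, the quantity $\log h$ exceeds every fixed polynomial in $L$ when $\nu$ is large.

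If $\Gamma$ is 3-colorable, then $\chi_N\le W$. Otherwise the game is $(1/\beta)$-mixing, and its value is at most $3Lh^{-1/L}\le h^{-13/(20L)}\le\beta^{-6L-7}$. As $n\le h^{O(L^3)}$, we obtain
$$\frac{\chi_E}{W}\ \ge\ \Omega\Big(\frac{\beta}{2^L L^3\log h}\Big)\ \ge\ h^{1/(40L^2)}\ \ge\ n^{\Omega(1/L^5)} .$$

**Running Time and the Hardness Factor.** First take $h=\lceil\nu^{1/L^3}\rceil$. The reduction then runs in time $\mathrm{poly}(\nu)$. Since $n\ge\nu$, we have $L=O(\log\log n)$. This proves Theorem 1.1.

Next fix any $\delta>0$, and take $h=2^{\lceil\nu^{\delta/2}\rceil}$. Since $n\ge h$, we have $L\le2\log\log\log n$ for large $\nu$. For a small enough $c$, independent of $\delta$, a polynomial-time $n^{c/(\log\log\log n)^5}$-approximation would therefore decide 3COL in time $2^{O(\nu^\delta)}$. As $\delta$ is arbitrary and 3COL is NP-complete, Theorem 1.2 follows.

## 5 From 3COL to Nested Games

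This section proves Theorem 3.1. At level 0, one prover announces values of a polynomial that encodes a coloring. Each later level passes a random surface through the points whose values have been announced, and asks for one more value on that surface. The restriction to the surface is then re-encoded with smaller degree for the next level. At level $L$, the restriction is small enough to be written in a label.

### 5.1 The Construction

**Parameters.** Let $m=L^3$ and $K=L+2$. Let $q$ be the least power of 3 with $q\ge h^{5c_1}$. Fix $H\subseteq\mathbb F$ with $|H|=\lceil\nu^{1/m}\rceil\le h$, and identify $V(\Gamma)$ with a subset of $H^m$.

Set $d_1=8m|H|$. For $1\le j<L$, let $b_j$ be the least positive integer with $b_j^2>Kd_j$, and set $d_{j+1}=4b_j$. Then $d_{j+1}\le8\sqrt{Kd_j}$, so by induction
$$d_j\le64K\cdot d_1^{\,2^{1-j}}.$$
Since $d_1\le\nu$ and $2^{L-1}\ge\log\nu$, this gives $d_L\le128K$. It also gives $\prod_{j<L}b_j\le(64K)^Ld_1$.

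For the soundness analysis, set $\Delta_L=K(d_L+K)$ and $\Delta_j=b_j\Delta_{j+1}$ for $1\le j<L$. For large $\nu$, all $\Delta_j$ are at most $h^2$.

**Arithmetization.** Let $Z_H(X)=\prod_{a\in H}(X-a)$, and write $w=(x,x')\in\mathbb F^m\times\mathbb F^m$. Let $\hat\Gamma(w)$ be the polynomial of degree less than $|H|$ in each variable that agrees on $H^{2m}$ with the 0/1 indicator of the edges of $\Gamma$. Consider the identity
$$\hat\Gamma(w)\big((A(x)-A(x'))^2-1\big)=\sum_{i=1}^{2m}Z_H(w_i)\,G_i(w).\tag{1}$$

In characteristic 3, the pairs $a,a'$ with $(a-a')^2=1$ form disjoint triangles on $\mathbb F$. Hence, if any polynomials $A,G_1,\dots,G_{2m}$ satisfy (1), then $\Gamma$ is 3-colorable.

Conversely, suppose that $A$ extends a proper coloring by $\{0,1,-1\}$. Then the left side of (1) vanishes on $H^{2m}$. Dividing it successively by the polynomials $Z_H(w_i)$ produces suitable $G_i$, whose degrees are at most that of the left side.

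**Seeds.** Let $m_1=2m+2$, and let $m_j=4$ for $j\ge2$. Level $j\ge1$ works in the space $\mathbb F^{m_j+2}$, with coordinates $X_1,\dots,X_{m_j},\xi_1,\xi_2$. We identify $\mathbb F^{m_j}$ with the subspace $\xi_1=\xi_2=0$. A seed is a tuple
$$\omega=(\tau_0,\mu_1,\tau_1,\dots,\mu_L,\tau_L),$$
where $\tau_0=(w,r)\in\mathbb F^{2m}\times\mathbb F$, and where $\mu_j\in(\mathbb F^{m_j+2})^2$ and $\tau_j\in\mathcal T$ for $j\ge1$.

Put $t_1=x_1$, $t_2=x'_1$ and $t_3=r$. For $j\ge1$, let $t_{j+3}$ be the first coordinate of $\tau_j$. Level $j$ has $j+2$ *anchors* $p_{j,i}\in\mathbb F^{m_j}$. At level 1 they are
$$p_{1,1}=(x,0,\dots,0),\qquad p_{1,2}=(x',0,\dots,0),\qquad p_{1,3}=(r,w,1).$$
For $1\le j<L$, let $\psi_j(t,s)=(t,t^{b_j},s,s^{b_j})$. The anchors of level $j+1$ are
$$p_{j+1,i}=\psi_j(t_i,0)\ \text{ for } i\le j+2,\qquad p_{j+1,j+3}=\psi_j(\tau_j).$$
Thus the first coordinate of $p_{j,i}$ is always $t_i$.

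Let $Z_j(t)=\prod_{i\le j+2}(t-t_i)$. If $t_1,\dots,t_{j+2}$ are distinct, let $\gamma_j$ be the curve of degree at most $j+1$ with $\gamma_j(t_i)=p_{j,i}$ for all $i\le j+2$. Otherwise let $\gamma_j=0$. Let $S_j$ be the surface defined by $\gamma_j$, $Z_j$ and $\mu_j$, and put $y_j=S_j(\tau_j)$.

A seed is *good* if:

- $t_1,t_2\notin H$, and $t_1,\dots,t_K$ are distinct;
- $\xi_1(y_j)\ne0$ for all $1\le j\le L$;
- the $(\xi_1,\xi_2)$-parts of the two vectors in $\mu_L$ are linearly independent.

These conditions fail with probability at most $(2|H|+K^2+L+2)/q<1/2$. For a good seed, $S_j(t_i,0)=p_{j,i}$ for all $i\le j+2$.

**Questions.** We describe each partition by the information that it reveals. The contexts $\kappa_0$ and $\kappa_1$ reveal nothing. For $1\le j\le L$, put
$$\kappa_{j+1}=(\tau_0,\mu_1,\dots,\tau_{j-1},\mu_j).$$
This prefix determines $S_1,\dots,S_j$ and $y_1,\dots,y_{j-1}$, and it omits $\tau_j$. The context of level $j$ is $\kappa_j$.

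At level 0, the left question is $w$ and the right question reveals nothing. At level $j\ge1$ there is a *point question* $(\kappa_j,y_j)$ and a *surface question* $\kappa_{j+1}$. The surface question goes to the left prover for odd $j$ and to the right prover for even $j$. The point question goes to the other prover.

For $1\le j<L$, the point question of level $j+1$ determines the surface question of level $j$, and the surface question of level $j+1$ determines the point question of level $j$. Also, $\kappa_2$ determines $w$. This gives (N2). Properties (N1) and (N3) hold by construction.

Level 0 is $0$-mixing, because its right partition is trivial. For $j\ge1$, fix a context, a set $U$ of surface questions and a set $V$ of points. Apply Observation 2.4 to $\varphi=\mathbf 1_V-\Pr[V]$, separately for each $\tau_{j-1}$. By Cauchy–Schwarz,
$$\Pr[U\cap V]-\Pr[U]\Pr[V]=\mathbf E\big[\mathbf 1_U\cdot\mathbf E_{\tau_j}\varphi(y_j)\big]\le\sqrt{(K/q)\Pr[U]\Pr[V]}.$$
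So the game is $(1/h)$-mixing.

**Labels.** The label sets are the following vector spaces:

- $\Lambda_0=\mathbb F^{2m+1}$;
- for $1\le j<L$, $\Lambda_j$ consists of the scalar multiples of the polynomial $\xi_1$;
- $\Lambda_L$ consists of the polynomials in $X_1,\xi_1,\xi_2$ of degree at most $d_L+K$ that vanish when $\xi_1=\xi_2=0$.

The space $\Lambda_L$ has dimension $O(L^3)$. Hence $h^{L^3}\le N\le h^{O(L^3)}$.

**The Test.** Given a good seed and a transcript, the verifier computes *claimed values* $z_1,\dots,z_{L+3}$.

It reads the left level-0 label as $(z_1,z_2,g_2,\dots,g_{2m})$. Since $Z_H(w_1)\ne0$, there is a unique $g_1$ with
$$\hat\Gamma(w)\big((z_1-z_2)^2-1\big)=\sum_{i=1}^{2m} Z_H(w_i)\,g_i.\tag{2}$$
It sets $z_3=\sum_i g_ir^{i-1}$. For $1\le j\le L$, it lets $z_{j+3}$ be the value at $y_j$ of the label of the level-$j$ point question.

Let $I$ be the polynomial of degree less than $K$ with $I(t_i)=z_i$ for $i\le K$, and let $e$ be the label of the level-$L$ surface question. The verifier accepts if and only if
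$$z_{L+3}=I(t_{L+3})+e(y_L).\tag{3}$$
The remaining labels are not examined.

Evaluation at $y_L$ is a nonzero linear functional on $\Lambda_L$, since $\xi_1(y_L)\neq0$. So a good seed has exactly $R^2/q$ accepting transcripts, and $\rho=R/q$. The whole game can be written down in time $h^{O(L^3)}$.

### 5.2 The Yes Case

Assume that $\Gamma$ is 3-colorable. For each $c=(c_0,\dots,c_L)\in\Lambda$, we define polynomials $E_1,\dots,E_L$ that do not involve $\xi_1$ or $\xi_2$.

Let $A_0$, of degree at most $m|H|$, extend a proper coloring by $\{0,1,-1\}$. Write $c_0=(\alpha,\alpha',\alpha_2,\dots,\alpha_{2m})$, and put
$$A=A_0+(\alpha+\alpha'X_1)Z_H(X_1).$$
Fix polynomials $G_i$ satisfying (1), in a way that depends only on $(\alpha,\alpha')$. Then, for each $i\ge2$, add $\alpha_iZ_H(w_1)$ to $G_i$ and subtract $\alpha_iZ_H(w_i)$ from $G_1$. Identity (1) is preserved.

If $w$ comes from a good seed, the map
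$$c_0\mapsto\big(A(x),A(x'),G_2(w),\dots,G_{2m}(w)\big)\tag{4}$$
is a permutation of $\Lambda_0$. Indeed, $x_1$ and $x_1'$ are distinct and lie outside $H$, so the first two entries determine $(\alpha,\alpha')$. The other entries then determine the $\alpha_i$.

Define
$$E_1=(1-X_{2m+2})\,A(X_1,\dots,X_m)+X_{2m+2}\sum_{i=1}^{2m}X_1^{i-1}G_i(X_2,\dots,X_{2m+1}),$$
which has degree at most $d_1$.

Suppose that $E_j$ has degree at most $d_j$, where $j<L$. Then $(E_j+c_j)\circ S_j$ has degree at most $Kd_j<b_j^2$. Writing its exponents in base $b_j$ gives a polynomial $E_{j+1}$ in four variables, of degree at most $d_{j+1}$, with
$$E_{j+1}\circ\psi_j=(E_j+c_j)\circ S_j.\tag{5}$$
Each $E_j$ depends only on $\kappa_j$ and $c_{<j}$.

**Claim 5.1.** *Fix a good seed, and let $I^*$ be the polynomial of degree less than $K$ with $I^*(t_i)=E_L(p_{L,i})$ for $i\le K$. There is $e^*\in\Lambda_L$, depending only on $\kappa_{L+1}$ and $c_{<L}$, such that*
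$$E_L(S_L(t,s))=I^*(t)+e^*(S_L(t,s)).$$

*Proof.* Give $t$ weight 1 and $s$ weight $K$. Every coordinate of $S_L$ has weighted degree at most $K$, so $E_L\circ S_L$ has weighted degree at most $Kd_L$. Expand the coefficient of each power of $s$ in powers of $Z_L$, which has degree $K$. This gives
$$E_L\circ S_L=\sum_{a+b\le d_L}I_{a,b}(t)\,Z_L(t)^a s^b,\qquad\deg I_{a,b}<K.$$
Evaluating at the points $(t_i,0)$ shows that $I_{0,0}=I^*$.

Write $\mu_L=(u,v)$. The curve $\gamma_L$ lies in the subspace $\xi_1=\xi_2=0$, and the $\xi$-parts of $u$ and $v$ are independent. So there are linear forms $\ell_1,\ell_2$ in $\xi_1,\xi_2$ with $\ell_1\circ S_L=Z_L(t)$ and $\ell_2\circ S_L=s$. The first coordinate of $\gamma_L(t)$ is $t$, so the form $\ell_0=X_1-u_1\ell_1-v_1\ell_2$ satisfies $\ell_0\circ S_L=t$. Take
$$e^*=\sum_{(a,b)\ne(0,0)}I_{a,b}(\ell_0)\,\ell_1^a\,\ell_2^b .\qquad∎$$

We now define the random family. Questions that contain no good seed receive arbitrary permutations. The left level-0 question uses (4). Every other permutation is a translation $c_j\mapsto c_j+o$. The offsets $o\in\Lambda_j$ are chosen independently for each question and each prefix $c_{<j}$:

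- for a point question, $o$ is uniform subject to $o(y_j)=E_j(y_j)$, which is feasible because $\xi_1(y_j)\ne0$;
- for a level-$L$ surface question, $o=e^*$;
- for all other questions, $o$ is uniform.

Fix a good seed, and consider the claimed values of $\sigma_c$. We have $z_i=E_1(p_{1,i})$ for $i\le3$, and $z_{j+3}=(E_j+c_j)(y_j)$ for $j\ge1$. Since $c_j$ vanishes on the anchors, induction using (5) gives $z_i=E_j(p_{j,i})$ for all $j\le L$ and $i\le j+2$. In particular, $I=I^*$.

Now let $c$ be uniform, and reveal $c_j$ and the two offsets one level at a time. At each level $j<L$, one of the offsets is uniform. The pair of labels is therefore uniform in $\Lambda_j^2$, whatever happened earlier.

At level $L$, the surface label $c_L+e^*$ is uniform. The point label differs from it by $o-e^*$, which is independent of $c_L$. By Claim 5.1, this difference is uniform among the elements of $\Lambda_L$ whose value at $y_L$ is $I(t_{L+3})$. That is exactly condition (3). So $\sigma_c(\omega)$ is uniform in $\mathrm{Acc}(\omega)$, and the game is uniformly satisfiable.

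### 5.3 The No Case

Assume that $\Gamma$ is not 3-colorable, and fix a strategy. For $j\ge1$ and a context $\kappa_j$, let $f_{\kappa_j}(y)$ be the value at $y$ of the label of the point question $(\kappa_j,y)$. Thus $z_{j+3}=f_{\kappa_j}(y_j)$. Let $\epsilon=h^{-1/L}$ and $M_j=(4/\epsilon)^{L-j}$, so that $M_0=4^Lh\le h^2$.

**Claim 5.2.** *For each $1\le j\le L$, there are lists $\mathcal G(\kappa_j)$ of at most $M_{j-1}$ polynomials on $\mathbb F^{m_j+2}$, of degree at most $\Delta_j$, with the following property. Outside an event of probability at most $2\epsilon(L-j+1)$, whenever the strategy wins, some $P\in\mathcal G(\kappa_j)$ satisfies $P(p_{j,i})=z_i$ for all $i\le j+2$.*

We first complete the proof of Theorem 3.1 using the claim. For $j=1$ the list does not depend on the seed. Fix a polynomial $P$ in it. Put $A(x)=P(x,0,\dots,0)$, and let $G_i(w)$ be the coefficient of $r^{i-1}$ in $P(r,w,1,0,0)$.

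The values $z_1,z_2,g_1,\dots,g_{2m}$ depend only on $w$. If $P(p_{1,i})=z_i$ for $i\le3$, then one of two events occurs.

- The polynomials $P(r,w,1,0,0)$ and $\sum_ig_ir^{i-1}$ in the variable $r$ are different, but agree at the chosen $r$. This has probability at most $(\Delta_1+2m)/q$.
- These polynomials are equal. Then $g_i=G_i(w)$ for all $i$, so by (2), equation (1) holds at $w$. Since $\Gamma$ is not 3-colorable, (1) is not a polynomial identity. This event therefore has probability at most $(2\Delta_1+2m|H|)/q$.

Summing over the list, the strategy wins with probability at most $2\epsilon L+h^2\cdot4h^2/q\le3\epsilon L$, as required.

*Proof of Claim 5.2.* We use downward induction on $j$. We first find lists $\mathcal L(\kappa_{j+1})$ of at most $M_j$ bivariate polynomials of degree at most $\Delta_j$. Outside an event of probability at most $2\epsilon(L-j)$, a win will imply that some $g\in\mathcal L(\kappa_{j+1})$ satisfies
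$$g(t_i,0)=z_i\ \text{ for } i\le j+2,\qquad g(\tau_j)=f_{\kappa_j}(S_j(\tau_j)).\tag{6}$$

For $j=L$, take the single polynomial $g=I+e\circ S_L$ from the test, or the empty list if $\kappa_{L+1}$ extends to no good seed. The values $z_1,\dots,z_K$ and the label $e$ are determined by $\kappa_{L+1}$, and hence so is $g$. It satisfies (6), because $e$ vanishes on the anchors and (3) holds.

For $j<L$, take the polynomials $P\circ\psi_j$ with $P\in\mathcal G(\kappa_{j+1})$. Their degrees are at most $b_j\Delta_{j+1}=\Delta_j$. Condition (6) follows from the induction hypothesis and the definition of the anchors.

Next, let $\theta=\epsilon/M_j\ge h^{-2}$. Since $(m_j+2)K\Delta_j/\theta\le h^5$, Lemma 2.5 applies to $f_{\kappa_j}$ with degree $\Delta_j$. Let $\mathcal G(\kappa_j)$ be the resulting list, of size at most $4/\theta=M_{j-1}$. We exclude two more events.

- The conclusion of Lemma 2.5 fails for $S_j$. This has probability at most $\theta\le\epsilon$, because $\gamma_j$ and $Z_j$ are fixed before $\mu_j$ is drawn.
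- Some $g\in\mathcal L(\kappa_{j+1})$ agrees with $f_{\kappa_j}\circ S_j$ at $\tau_j$, but on less than a $\theta$ fraction of $\mathcal T$. This has probability at most $M_j\theta=\epsilon$, because $\tau_j$ is independent of $\kappa_{j+1}$.

Outside these events, a polynomial $g\in\mathcal L(\kappa_{j+1})$ satisfying (6) equals $P\circ S_j$ for some $P\in\mathcal G(\kappa_j)$. Then $P(p_{j,i})=g(t_i,0)=z_i$ for all $i\le j+2$. ∎

## 6 From Nested Games to Path Coloring

This section proves Theorem 3.2. For $0\le j\le L$, define
$$R_j=\prod_{i>j}|\Lambda_i|,\qquad N_j=|\kappa|\cdot R_j\quad\text{for any }\kappa\in\mathcal K_j .$$

### 6.1 The Construction

**Demand Pairs.** For each $\omega\in\Omega$ and $a\in\Lambda$ there is a left terminal $s(\omega,a)$ and a right terminal $t(\omega,a)$. For each $(a,a')\in\mathrm{Acc}(\omega)$, the set $\mathcal M$ contains the pair $(s(\omega,a),t(\omega,a'))$. We call $\omega$ the seed of this pair. Note that $\rho N/2\le|\mathcal M|\le N^2$.

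**Boxes.** We arrange the terminals in a rooted tree, whose nodes are called *boxes*. Each box has a *width*.

For every left level-$j$ question $Q$ and prefix $a_{\le j}$, there is a left level-$j$ box $(Q,a_{\le j})$ of width $N_j$. It contains the terminals $s(\omega,a)$ for which $\omega\in Q$ and $a$ extends $a_{\le j}$. Right boxes are defined in the same way. By (N2), each level-$j$ box with $j\geq1$ lies in a unique level-$(j-1)$ box, which is its parent.

The root has width $N$, and its children are the level-0 boxes of both sides. The leaves are the terminals. Each has width 1 and is a child of the level-$L$ box containing it.

**The Graph.** A *shifter* with $k$ lanes consists of $k$ parallel horizontal paths, divided into $k^2$ consecutive stages. Each stage has one edge between every two adjacent lanes, and all these edges have distinct endpoints.

Suppose that disjoint paths run along some of the lanes. In one stage, any one of them can move to an adjacent empty lane. So paths that enter on consecutive lanes can leave on any equally large set of consecutive lanes, in the same order.

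We turn each box of width $w$ into a plane graph with $w$ entry ports on its left and $w$ exit ports on its right. A leaf is a single vertex, which serves as both ports.

Now consider a box of width $w$ whose children $B_1,\dots,B_p$ have width $w'$. Draw $2w+w'$ lanes, and place along them the sequence
$$\text{shifter},\ B_1,\ \text{shifter},\ B_2,\ \dots,\ B_p,\ \text{shifter}.$$
Each $B_i$ replaces a stretch of the middle $w'$ lanes, and is joined to them by one edge at each entry port and one at each exit port. The top $w$ lanes pass above $B_i$, and the bottom $w$ lanes pass below it. The ports of the new box are the left and right ends of its top $w$ lanes.

Let $G$ be the graph of the root. It is planar and has maximum degree 3. There are $O(LN)$ shifters with $O(N^3)$ vertices each, so $n=O(LN^4)$. The level-$j$ boxes are disjoint connected subgraphs, and exactly $2N_j$ edges leave each of them.

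### 6.2 From Strategies to Colorings

Assume that the game is uniformly satisfiable, and fix a family in the support of the distribution. Every strategy $\sigma_c$ then wins on every good seed. Let $D$ be the set of demand pairs given by the transcripts $\sigma_c(\omega)$, over all $c\in\Lambda$ and all good $\omega$.

**Lemma 6.1.** *The pairs in $D$ can be routed by node-disjoint paths.*

*Proof.* Call the $N$ elements of $\Omega\times\Lambda$ *wires*. For $\kappa\in\mathcal K_j$ and a prefix $c_{\le j}$, let $J(\kappa,c_{\le j})$ be the set of wires $(\omega,c)$ with $\omega\in\kappa$ and $c$ extending $c_{\le j}$. It has $N_j$ elements. These sets form a laminar family, so we can order the wires so that each set is an interval.

We assign to every box $B$ an interval $J(B)$ whose length is the width of $B$. The root receives all wires. For a box $(Q,a_{\le j})$, Definition 3 gives a unique prefix $c_{\le j}$ whose strategies answer $a_{\le j}$ to $Q$ and to the earlier questions on its side that contain it. This box receives $J(\kappa,c_{\le j})$, where $\kappa$ is the level-$j$ context containing $Q$. A terminal with seed $\omega$ and labels $a$ receives the unique wire $(\omega,c)$ for which $\sigma_c$ gives the labels $a$ on that side. The interval of a child always lies in the interval of its parent.

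We show by induction from the leaves that each box $B$ has node-disjoint paths, one per wire of $J(B)$, that join its entry ports to its exit ports in order and pass through each terminal of $B$ on the path of its wire. This is trivial for a leaf.

Let $B$ have width $w$, and suppose that $k$ wires of $J(B)$ precede $J(B_i)$. Use the shifter before $B_i$ to move the $w$ paths to lanes $w-k+1,\dots,2w-k$. Exactly the wires of $J(B_i)$ now occupy the middle lanes. They traverse $B_i$ by induction, and the other wires bypass it. The last shifter returns the paths to the top $w$ lanes.

At the root, both terminals of the pair given by $\sigma_c(\omega)$ lie on the path of the wire $(\omega,c)$. We route the pair along the subpath between them. ∎

For a fixed good seed, the $R$ transcripts $\sigma_c(\omega)$ are distinct. By uniformity, each demand pair belongs to $D$ with probability $R/(\rho R)=1/\rho$.

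Draw $W=\rho\lceil2\log N+1\rceil$ families independently. The probability that some pair lies in none of the resulting sets is at most $N^2e^{-W/\rho}<1$. Hence $\chi_N\le W$.

### 6.3 From Routings to Strategies

Assume that the game is $(1/\beta)$-mixing and has value at most $\beta^{-6L-7}$.

**Theorem 6.2.** *If $D\subseteq\mathcal M$ can be routed by node-disjoint paths, then $|D|=O(2^LN/\beta)$.*

By Observation 2.2, the same bound holds for edge-disjoint paths. Since $|\mathcal M|\ge\rho N/2$, this gives $\chi_E=\Omega(\rho\beta/2^L)$ and completes the proof of Theorem 3.2.

It remains to prove Theorem 6.2. Fix a node-disjoint routing of $D$. No terminal belongs to two pairs of $D$. We say that a set of pairs *uses* a box if one of its terminals lies in that box.

**Lemma 6.3.** *There is an absolute constant $C\ge2$ for which the following holds. For every level $j$ and every $Y\subseteq D$, one can discard at most half of $Y$ and partition the rest into groups of at most $CN_j$ pairs, so that no level-$j$ box is used by two groups.*

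*Proof.* Associate with each pair the union of its path and the two level-$j$ boxes containing its terminals. These sets are connected, so their intersection graph is a string graph.

Every routing path has one left and one right terminal. A path that meets a level-$j$ box must therefore use an edge leaving it, so at most $2N_j$ paths meet the box. The paths are disjoint, and so are the boxes. Hence two pairs are adjacent only if the path of one meets a box of the other. It follows that any $k$ pairs span at most $4N_jk$ edges.

Apply Theorem 2.1 repeatedly to components with more than $CN_j$ vertices. Splitting a component of size $k$ discards at most $2c_0\sqrt{N_jk}$ pairs, and we charge $2c_0\sqrt{N_j/k}$ to each of its members. The components containing a fixed pair shrink by a factor of at least $3/2$ at each step. Its total charge is therefore at most
$$\frac{2c_0}{\sqrt C}\sum_{i\ge0}(2/3)^{i/2}\le\frac{11c_0}{\sqrt C}\le\frac12$$
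for $C=500c_0^2$. The final components are the groups. Two surviving pairs that use the same box are adjacent, so they lie in the same group. ∎

We construct sets $D=D_{-1}\supseteq D_0\supseteq\dots\supseteq D_L$, and partition each $D_j$ into *level-$j$ clusters*. The set $D_{-1}$ is a single cluster. A *level-$j$ cell* consists of the pairs of one level-$(j-1)$ cluster whose seeds lie in one context of $\mathcal K_j$. For every $j\ge0$ we ensure that:

- **(P1)** each level-$j$ cluster lies in a level-$j$ cell, and each cell contains at most $\beta^2|\Lambda_j|$ clusters;
- **(P2)** each level-$j$ box is used by at most one level-$j$ cluster;
- **(P3)** for each level-$j$ question $Q$, each level-$j$ cluster uses at most $\beta^2$ boxes of the form $(Q,a_{\le j})$.

Suppose that $D_{j-1}$ has been constructed. We obtain $D_j$ in two steps.

**Step 1 [Forming the clusters].** Every level-$j$ cell has at most $\beta^2|\Lambda_j|N_j$ pairs. For $j=0$ this holds because $|D|\le N=|\Lambda_0|N_0$. For $j\ge1$, the context of the cell is a level-$(j-1)$ question by (N3). By (P3), the cell uses at most $\beta^2$ boxes of that question, and each of them contains $|\Lambda_j|N_j$ terminals.

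Apply Lemma 6.3 to each cell. Then, as long as a cell has two groups with at most $N_j$ pairs each, merge them. The resulting groups are the clusters. Each has at most $CN_j$ pairs, and in each cell all but at most one have more than $N_j$ pairs. This gives (P1).

All pairs of $D_{j-1}$ that use a given level-$j$ box lie in one cell. This is trivial for $j=0$, and otherwise follows from (N1) and from (P2) at level $j-1$. So (P2) holds at level $j$.

**Step 2 [Removing overloaded questions].** Consider a cluster $Y$ with context $\kappa$. For $\omega\in\kappa$, let $n_Y(\omega)$ be the number of left level-$j$ boxes used by $Y$ whose question contains $\omega$. Define $n'_Y(\omega)$ in the same way for right boxes, and put
$$\mathrm{vol}(Y)=\mathbf E_{\omega\in\kappa}\big[n_Y(\omega)+n'_Y(\omega)\big].$$
Every level-$j$ question has $R/R_j$ boxes. By (P2),
$$\sum_Y\mathrm{vol}(Y)\le\frac{|\Omega|}{|\kappa|}\cdot\frac{2R}{R_j}=\frac{2N}{N_j}.\tag{7}$$

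First delete every cluster of volume more than $\beta$. By (7), this removes at most $2CN/\beta$ pairs. From every other cluster $Y$, delete the pairs whose seed satisfies $\max(n_Y,n'_Y)>\beta^2$. This establishes (P3), and preserves (P1) and (P2).

We now bound the second loss. A level-$j$ box has at most $R_j$ terminals with a given seed. So $Y$ has at most $R_j\min(n_Y(\omega),n'_Y(\omega))$ pairs with seed $\omega$. Markov's inequality gives $\Pr[n_Y>\beta^2]\le1/\beta$, and mixing then yields
$$\begin{aligned}\mathbf E\big[\min(n_Y,n_Y')\,\mathbf 1_{n_Y>\beta^2}\big]
&=\sum_{i\ge1}\Pr\big[n_Y\ge i,\ n_Y>\beta^2,\ n'_Y\ge i\big]\\
&\le\sum_{i\ge1}\Big(\frac{\Pr[n'_Y\ge i]}{\beta}+\frac{\Pr[n_Y\ge i]+\Pr[n'_Y\ge i]}{2\beta}\Big)\\
&=\frac{\mathbf E[n'_Y]}{\beta}+\frac{\mathrm{vol}(Y)}{2\beta}.\end{aligned}$$
Adding the symmetric bound, $Y$ loses at most $2N_j\,\mathrm{vol}(Y)/\beta$ pairs. By (7), these losses total at most $4N/\beta$.

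The two steps give $|D_j|\ge|D_{j-1}|/2-(2C+4)N/\beta$, and hence
$$|D_L|\ge2^{-L-1}|D|-(4C+8)N/\beta.\tag{8}$$

**Decoding a Strategy.** We select clusters at random, one level at a time, starting from the single cluster $D_{-1}$. For a context $\kappa\in\mathcal K_j$, consider the cell determined by $\kappa$ and by the cluster selected for its parent context. Select one of the clusters in this cell uniformly.

Then, for each level-$j$ question $Q\subseteq\kappa$, independently choose a uniform box $(Q,a_{\le j})$ among those used by the selected cluster, and answer $Q$ with $a_j$. Wherever there is nothing to choose from, answer arbitrarily. This defines a strategy $\sigma$.

Fix a pair in $D_L$, with seed $\omega$ and transcript $(a,a')$. Suppose that its clusters have been selected at all levels before $j$. By (P1) and (P3), its level-$j$ cluster and both of its level-$j$ boxes are selected with probability at least $1/(\beta^6|\Lambda_j|)$. Therefore
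$$\Pr\big[\sigma(\omega)=(a,a')\big]\ge\frac1{\beta^{6L+6}R}.$$

For different pairs with the same seed, these events are disjoint, and each of them implies that $\sigma$ wins on that seed. The value of the game is thus at least $|D_L|/(\beta^{6L+6}N)$, which gives $|D_L|\le N/\beta$. Together with (8), we conclude that
$$|D|\le2^{L+1}(4C+9)\,N/\beta.$$
This proves Theorem 6.2. ∎

## Appendix: Proof of Lemma 2.5

Apply Theorem 2.3 with $\delta=\theta^2/16$, obtaining a list $\mathcal G_0$. Let $\mathcal G$ consist of those members of $\mathcal G_0$ that agree with $f$ on at least a $\theta/2$ fraction of $\mathbb F^m$. All estimates below that involve $q$ hold once $c_1$ is large enough.

Two distinct polynomials of degree at most $\Delta$ agree on at most a $\Delta/q$ fraction of the points. If $\mathcal G$ had $k=\lfloor4/\theta\rfloor+1$ distinct members, their agreement sets with $f$ would cover a fraction of at least $k\theta/2-k^2\Delta/q>1$ of the space. So $|\mathcal G|\le4/\theta$.

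Fix $\gamma$ and $Z$. Call $\mu$ *bad* if some polynomial $g_\mu$ of degree at most $\Delta$ agrees with $f\circ S$ on at least a $\theta$ fraction of $\mathcal T$, but differs from $P\circ S$ for every $P\in\mathcal G_0$. Fix one such $g_\mu$ for each bad $\mu$.

Let $\mathcal E$ be the event that $\mu$ is bad, that $g_\mu(\tau)=f(S(\tau))$, and that no member of $\mathcal G_0$ agrees with $f$ at $S(\tau)$. Each $P\circ S$ with $P\in\mathcal G_0$ agrees with $g_\mu$ on at most a $2K\Delta/q$ fraction of $\mathcal T$. Hence
$$\Pr[\mathcal E]\ge\Pr[\mu\text{ is bad}]\cdot\big(\theta-2|\mathcal G_0|K\Delta/q\big)\ge\frac{3\theta}4\Pr[\mu\text{ is bad}].$$

For an upper bound, note that $Z(t)\ne0$ and $v\ne0$ except with probability $(K+1)/q$. Conditioned on this, $s\mapsto S(t,s)$ parametrizes a uniformly random line, and $g_\mu(t,\cdot)$ is a polynomial on that line that is chosen independently of $s$. (We put $g_\mu=0$ if $\mu$ is not bad.) Theorem 2.3 extends to such randomized assignments by averaging. Excluding $s=0$ increases the probability by a factor of at most 2. Thus $\Pr[\mathcal E]\le2\delta+(K+1)/q\le3\delta$, and $\mu$ is bad with probability at most $\theta/4$.

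Finally, consider $P\in\mathcal G_0\setminus\mathcal G$. By Observation 2.4 and Chebyshev's inequality, the probability that $P\circ S$ agrees with $f\circ S$ on at least a $\theta$ fraction of $\mathcal T$ is at most $4K/(q\theta^2)$. Summed over all such $P$, this is at most $\theta/2$. If $\mu$ is not bad and this happens for no such $P$, then the conclusion of the lemma holds. ∎
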